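\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\HH}{{\cal H}}
\newcommand{\NN}{{\cal N}}
\newcommand{\FF}{{\cal F}}
\newcommand{\TT}{{\cal T}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}{\tfrac{i\pi}2}
\newcommand{\QED}{\hspace*{\fill}Q.E.D.\vskip2mm}
\newcommand{\head}[1]{\vskip2mm\noindent{\bf #1}}
\begin{document}
\title{\bf Local Observables in Integrable Boundary QFT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Massive quantum field theories on the half-space $x>0$ are constructed from a factorizing S-matrix and a reflection matrix without bound state poles. The local algebras are relative commutants in a non-local net on the boundary. They are shown to be isomorphic to those of the theory without boundary, because the Ghoshal--Zamolodchikov boundary state converges to a normal state at every positive distance from the boundary. The theories are asymptotically complete and have the prescribed scattering data. The sinh-Gordon model and the $O(N)$ $\sigma$-models are covered.
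\end{abstract}

\noindent MSC 2020: 81T05, 81T40, 81U40

\section{Introduction}

In an integrable theory of particles of mass $m>0$ on the half-plane $M_+=\{(t,x):x>0\}$, every collision decomposes into two-particle processes, given by a matrix $S(\theta)$, and single reflections, given by a matrix $R(\theta)$. The equations for these data are due to Cherednik \cite{Ch} and to Ghoshal and Zamolodchikov \cite{GZ}, and many solutions are known. We are concerned with the inverse problem: is there a {\em local} quantum field theory on $M_+$ with given $S$ and $R$?

A Hilbert space with the expected particle structure is easy to write down \cite{LMZ}, and so is a field $\phi_+$ which creates one particle from the ground state $\Omega_+$. This field is not local. It can at best be localized in wedges which extend to spatial infinity, and then its test functions $h(\theta)$ are analytic in the strip $-\pi<\im\theta<0$. For one species of particles, the two-point function is
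\begin{equation}
\langle\Omega_+,\phi_+(h_1)\phi_+(h_2)\Omega_+\rangle=\int h_1(\theta-i\pi)\big(h_2(\theta)+R(\theta)h_2(-\theta)\big)\,d\theta .
\end{equation}
The first term is present also without a boundary. A shift of the contour turns the second into
\begin{equation}
\int R(u+\ip)\,h_2(-u-\ip)\,h_1(u-\ip)\,du .
\end{equation}
This is a functional of a two-particle wave function of the theory {\em without} boundary, continued by $-\ip$ in all rapidities. That continuation is the action of $\Delta^{1/4}$, where $\Delta$ is the modular operator of a wedge. One is led to expect that the ground state on a wedge algebra is
\begin{equation}
\omega(A)=\langle{\cal B},\Delta^{1/4}A\Omega\rangle ,
\end{equation}
where $\Omega$ is the Minkowski space vacuum and ${\cal B}$ is the boundary state of \cite{GZ}. But ${\cal B}$ is not a vector. It is an infinite sum of distributions, and neither the convergence nor the positivity of (1.3) is evident.

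To pass from non-local fields to local observables, we use the idea of Longo and Rehren \cite{LR}. They obtain the local algebras of a boundary {\em conformal} theory from a non-local net $I\mapsto B(I)$ on the boundary, as relative commutants
\begin{equation}
B_+(O)=B(L)\cap B(K)' .
\end{equation}
They then identify these algebras by comparison with a theory on the full plane. Formula (1.4) makes sense without conformal symmetry. We take for $B(I)$ the commutant of the fields $\phi_+$ in the wedge space-like to $I$. The comparison in \cite{LR} rests on finite index and Q-systems, which are not available here. Their place is taken by (1.3).

The main result is Thm.\ 2.4. It solves the inverse problem for every $R$ without poles in $0\le\im\theta\le\frac\pi2$, provided $S$ satisfies a bound on its time delay. In Sect.\ 3 we estimate the wave functions $\Delta^{1/4}A\Omega$ pointwise. In Sect.\ 4 we prove that (1.3) converges and equals the ground state. In Sect.\ 5 we identify the algebras (1.4) and compute the scattering operator. Sect.\ 6 verifies the hypotheses for the sinh-Gordon and $O(N)$ models.

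Let us describe the relation to earlier work. Local nets on $M_+$ have been constructed from chiral conformal nets \cite{LR,CKL}, including massless models with non-conformal boundary conditions \cite{LW}. For massive integrable models, the boundary Fock space is due to Liguori, Mintchev and Zhao \cite{LMZ}. The series (1.3) for one-point functions \cite{DPTW} and the boundary form factor program \cite{BPT} have been developed without proofs of convergence. Apart from models built from free fields, we know of no previous construction of a local theory with prescribed $S$ and $R$.

On the full plane, the use of wedge-local fields and relative commutants goes back to Schroer \cite{Sch}, Buchholz and Lechner \cite{BL} and Lechner \cite{Le}, and for matrix-valued $S$ to \cite{LS,AL}. We take the wedge algebras from these papers. Our Lemmas 3.1 and 3.2 are variants of their analyticity results, proved with the operator expansion of \cite{BC}. Their existence theorems for local observables require a minimal size of the double-cone, and for the $O(N)$ models an unproved intertwiner property. We therefore derive the split property that we need from our own estimate, as an auxiliary step. The use of a Coulomb gas energy to control many-particle contributions is borrowed from Kozlowski's work on sinh-Gordon form factors \cite{Ko}.

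\section{Algebraic boundary QFT with factorizing scattering}

\head{2.1. Geometry of the half-space.}

For $a=(t,s)$ let $W_a=\{(t',x):x-s>|t'-t|\}$ be the right wedge with tip $a$. If $a\in M_+$, its causal complement in $M_+$ is the triangle over the interval $I_a=(t-s,t+s)$ of the boundary. Every bounded interval is of this form. A double-cone with left corner $a$ and right corner $b$ is $O=W_a\cap W_b'$. It lies {\em within} $M_+$ if $a\in M_+$, and we then put $K=I_a$, $L=I_b$, so that $\bar K\subset L$.

\head{2.2. Scattering data.}

The particles carry an index in $V=\CC^d$. We use a basis in which charge conjugation is complex conjugation. Upper indices label rows, and repeated indices are summed. Fourier transforms are $\hat f(p)=\int f(x)e^{-ipx}dx$.

\head{2.1 Definition:} An {\em S-matrix} is a bounded analytic function $S$ on a strip $-2\kappa<\im\theta<\pi+2\kappa$, $0<\kappa<1$, with values in the operators on $V\otimes V$, such that for real arguments
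\begin{gather}
S(\theta)^*=S(\theta)^{-1}=S(-\theta),\qquad
S^{\alpha\beta}_{\gamma\delta}(i\pi-\theta)=S^{\gamma\alpha}_{\delta\beta}(\theta),\\
S(\theta)_{12}S(\theta+\theta')_{23}S(\theta')_{12}=S(\theta')_{23}S(\theta+\theta')_{12}S(\theta)_{23}.
\end{gather}
It is {\em admissible} if $S(0)=-1$, and there is an even, real, integrable Lipschitz function $\tau$ with
\begin{equation}
Q(\theta):=-iS(\theta)^{-1}S'(\theta)\le\tau(\theta),\qquad
2\pi-\hat\tau(p)\ge0\quad(\theta,p\in\RR),
\end{equation}
and with $2\pi-\hat\tau(p)\ge cp^2$ for small $p$ and some $c>0$.

The S-matrices of this definition are the regular S-matrices of \cite{AL} with one mass. Crossing symmetry, applied twice, gives $S^{\alpha\beta}_{\gamma\delta}=S^{\delta\gamma}_{\beta\alpha}$. The conditions on $\hat\tau$ hold whenever $\tau\ge0$ and $\int\tau\le2\pi$.

\head{2.2 Definition:} A {\em reflection matrix} for $S$ is a bounded continuous function $R$ on $0\le\im\theta\le\frac\pi2$, analytic inside, with values in the operators on $V$, such that for real arguments $R(\theta)^*=R(\theta)^{-1}=R(-\theta)$ and
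\begin{gather}
R(\theta)_1S(\theta+\theta')R(\theta')_1S(\theta'-\theta)=S(\theta'-\theta)R(\theta')_1S(\theta+\theta')R(\theta)_1,\\
k(u)S(2u)=k(-u).
\end{gather}
Here $k(u)$ is the row vector with entries $k_{\alpha\beta}(u)=R^\beta_\alpha(u+\ip)$.

These are the unitarity, reflection and boundary crossing equations of \cite{GZ}.

\head{2.3. Wedge algebras with and without boundary.}

On $F_n=L^2(\RR^n,V^{\otimes n})$ define, for $1\le j<n$,
\begin{equation}
\begin{aligned}
(D_j\xi)(\theta)&=S(\theta_{j+1}-\theta_j)_{j,j+1}\,\xi(\dots,\theta_{j+1},\theta_j,\dots),\\
(D_0\xi)(\theta)&=R(\theta_1)_1\,\xi(-\theta_1,\theta_2,\dots,\theta_n).
\end{aligned}
\end{equation}
By unitarity, (2.2) and (2.4), these generate a unitary representation $D$ of the group of signed permutations. Let $\Sigma_n$ be the sum of $D(w)$ over all permutations, and $\Sigma_n^+$ the sum over all signed permutations. The Hilbert spaces without and with boundary are $\HH=\bigoplus\Sigma_nF_n$ and $\HH_+=\bigoplus\Sigma_n^+F_n$, with vacua $\Omega$ and $\Omega_+$. We write $P_n$ for the projection of $\HH$ onto the $n$-particle space, and
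\[
[\xi]=(n!)^{-1/2}\Sigma_n\xi,\qquad[\xi]_+=(2^nn!)^{-1/2}\Sigma_n^+\xi\qquad(\xi\in F_n).
\]
The translation $U(t,s)$ multiplies by $\exp im\sum_j(t\cosh\theta_j-s\sinh\theta_j)$. On $\HH_+$ only the time translations act. Their generator has spectrum $\{0\}\cup[m,\infty)$, and $\Omega_+$ is the unique ground state.

Decomposition into cosets gives
\[
\Sigma_n=(1\otimes\Sigma_{n-1})\lambda_n=(\Sigma_{n-1}\otimes1)\rho_n,\qquad
\Sigma_n^+=(\Sigma^+_{n-1}\otimes1)(\rho_n+\rho_n'),
\]
where
\[
\lambda_n=\sum_{i=1}^nD_1\cdots D_{i-1},\quad
\rho_n=\sum_{i=1}^nD_{n-1}\cdots D_i,\quad
\rho_n'=\sum_{i=1}^nD_{n-1}\cdots D_1D_0D_1\cdots D_{i-1}.
\]
The $i$-th term moves the $i$-th particle to the first place, to the last place, or to the last place via the boundary, respectively.

Let $\hh_L$ and $\hh_R$ be the $V$-valued Hardy spaces $H^2$ of the strips $0<\im\theta<\pi$ and $-\pi<\im\theta<0$. For $g\in\hh_L$ and $h\in\hh_R(a):=U(a)\hh_R$ put
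\[
g^\flat(\theta)=\overline{g(\theta+i\pi)},\quad h^\sharp(\theta)=\overline{h(\theta-i\pi)},\quad
\ell(g)\xi=g\otimes\xi,\quad r(h)\xi=\xi\otimes h .
\]
The fields are defined on vectors of finite particle number by
\begin{equation}
\begin{aligned}
\phi_L(g)[\xi]&=[\ell(g)\xi+\ell(g^\flat)^*\lambda_n\xi],\\
\phi(h)[\xi]&=[r(h)\xi+r(h^\sharp)^*\rho_n\xi],\\
\phi_+(h)[\xi]_+&=[r(h)\xi+r(h^\sharp)^*(\rho_n+\rho_n')\xi]_+ .
\end{aligned}
\end{equation}
Each is the sum of a creation and an annihilation operator. On $n$-particle vectors, $\phi(h)$ is bounded by $\sqrt{n+1}\,(\|h\|+\|h^\sharp\|)$, and $\phi_+(h)$ by $\sqrt2$ times this number. Hence for $h=h^\sharp$ these fields are essentially self-adjoint, and products of their exponentials are given by convergent power series on vectors of finite particle number. We define
\[
\NN(a)=\{e^{i\phi(h)}:h=h^\sharp\in\hh_R(a)\}'',\qquad
\NN_+(a)=\{e^{i\phi_+(h)}:h=h^\sharp\in\hh_R(a)\}'' .
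\]
Both decrease with $W_a$. Since $\hh_R(a)$ is dense in $F_1$, induction on the particle number shows that $\Omega_+$ is cyclic for $\NN_+(a)$.

We quote the following facts about the theory without boundary \cite{BL,LS,AL}. For $g\in\hh_L$ and $h\in\hh_R$, the fields $\phi_L(g)$ and $\phi(h)$ commute on vectors of finite particle number, and so do their exponentials in the self-adjoint case. The algebra $\NN=\NN(0)$ is a factor of type III$_1$, with $\Omega$ cyclic and separating. Its modular group is $(\Delta^{it}\psi)(\theta)=\psi(\theta_1+2\pi t,\dots,\theta_n+2\pi t)$, and its modular conjugation acts on $F_1$ as complex conjugation. The local algebras on the full plane are $A(O)=\NN(a)\cap\NN(b)'$.

\head{2.3 Definition:} The {\em boundary net} and the {\em induced net} on $\HH_+$ are
\[
B(I_a):=\NN_+(a)'\quad(a\in M_+),\qquad B_+(O):=B(L)\cap B(K)' .
\]

The net $B_+$ is isotonous, local and covariant under time translations by construction. It is not clear at this point that it contains anything but multiples of $1$.

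\head{2.4 Theorem:} Let $S$ be admissible and $R$ a reflection matrix for $S$.

(i) For every $a\in M_+$ there is an isomorphism $\pi:\NN(a)\to\NN_+(a)$ of von Neumann algebras with $\pi(e^{i\phi(h)})=e^{i\phi_+(h)}$. The state $\langle\Omega_+,\pi(\cdot)\Omega_+\rangle$ is given by the norm convergent series (4.4), translated in time.

(ii) $B_+(O)=\pi(A(O))$ for every double-cone $O$ within $M_+$, and this is a factor of type III. The vector $\Omega_+$ is cyclic and separating for every $B_+(O)$ and every $B(I)$.

(iii) The incoming and the outgoing Haag--Ruelle states of $B_+$ both span $\HH_+$. On $n$ particles the scattering operator is $D(w_0)$, where $w_0$ changes the signs of all rapidities. Thus it is the factorized product of the $R(\theta_j)$ and the $S(\theta_j\pm\theta_i)$, $i<j$.

\section{Wave functions of wedge-local operators}

This section does not involve $R$. Constants $C,c>0$ may change from line to line, and never depend on the particle number.

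\head{3.1. Analyticity.}

We have to treat bounded operators and polynomials in the fields together. Let $\FF$ be the space of sesquilinear forms $X$ on the finite-particle vectors of $\HH$ which commute weakly with all $\phi_L(g)$, $g\in\hh_L$, and satisfy
\[
\|X\|_*:=\sup_{k,l}2^{-k-l}\|P_kXP_l\|<\infty .
\]
It contains $\NN$, with $\|A\|_*\le\|A\|$. It also contains the polynomials in $\phi(h)$, $h\in\hh_R$, and $(l+q)!/l!\le2^{l+q}q!$ gives
\begin{equation}
\|\phi(h_1)\cdots\phi(h_q)\|_*\le\sqrt{2^qq!}\;\prod_j(\|h_j\|+\|h_j^\sharp\|).
\end{equation}
Let ${\cal E}$ be the space of entire functions with Fourier transform in $C_c^\infty(\RR)$. The next lemma is proved in App.\ A.

\head{3.1 Lemma:} For $X\in\FF$, the vector $\psi=P_nX\Omega$ is in the domain of $\Delta^{1/2}$. For $0\le l\le n$ and $g_j\in{\cal E}$, each of its components satisfies
\[
\Big|\int\psi^\alpha(\theta)\prod_jg_j(\theta_j)\,d\theta\Big|\le2^{n+1}n!\,\|X\|_*\prod_{j\le l}\|g_j(\cdot-i\pi)\|_2\prod_{j>l}\|g_j\|_2 .
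\]

From now on we write $\Psi_n=\Psi_n^X:=\Delta^{1/4}P_nX\Omega$. This is $\psi$ with all arguments shifted by $-\ip$.

\head{3.2 Lemma:} $\Psi_n$ extends to a continuous function on $|\im\zeta_j|\le\kappa/8$, analytic inside, with
\begin{equation}
\|\Psi_n(\theta+iy)\|\le\|X\|_*\exp\Big(Cn\log(n+1)+C\sum_{i<j}(y_i-y_j)_+\Big).
\end{equation}
For fixed $\theta$, the map $A\mapsto\Psi^A_n(\theta)$ is normal on $\NN$.

{\it Proof:} Let $\|X\|_*=1$ and $\Psi=\Psi_n$. Fix $0\le\chi\in C_c^\infty(-1,1)$ with $\sum_{\nu\in\ZZ}\chi(p-\nu)=1$. For $\nu\in\ZZ^n$ let $\Psi_\nu$ have the Fourier transform $\hat\Psi(p)\prod\chi(p_j-\nu_j)$. These functions are entire, and $\sum\Psi_\nu=\Psi$ in $L^2$. We say that $y\in[-\frac\pi2,\frac\pi2]^n$ has {\em weight} $b$ if
\[
\sup_{\theta\in\RR^n}\|\Psi_\nu(\theta)\|\le b\,e^{y\cdot\nu}\quad\hbox{for all }\nu .
\]
The points of weight $b$ form a convex set. We need two further observations.

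(a) Let $q\in\{1,2\}$. If $|\int\Psi^\alpha\prod g_j|\le b\prod\|g_j(\cdot+iy_j)\|_q$ for all $\alpha$ and all $g_j\in{\cal E}$, then $y$ has weight $C^nb$. To see this, take $g_j(t)=e^{i\nu_j(\theta_j-t)}\check\chi(\theta_j-t)$, where $\check\chi$ is the inverse Fourier transform of $\chi$.

(b) Let $0<\eps\le1$. Suppose that for each $\sigma\in\{\pm1\}^n$ there is a point $y^\sigma$ of weight $b$ with $\sigma_j(y_j^\sigma-y_j)\ge\eps$ for all $j$. Then
\[
\sum_\nu\sup_\theta\|\Psi_\nu(\theta+iy)\|\le(C/\eps)^nb .
\]
Indeed, $\Psi_\nu$ is reproduced by convolution with a modulated fixed function in ${\cal E}^{\otimes n}$, so that $\sup\|\Psi_\nu(\cdot+iy)\|\le C^ne^{-y\cdot\nu}\sup\|\Psi_\nu\|$. Choosing $\sigma_j\nu_j\le0$, we bound this by $C^nb\,e^{-\eps\sum|\nu_j|}$.

By Lemma 3.1 and (a), the points $(-\frac\pi2,\dots,-\frac\pi2,\frac\pi2,\dots,\frac\pi2)$ have weight $b_0=C^nn!$. So does every point of their convex hull, the simplex $-\frac\pi2\le y_1\le\dots\le y_n\le\frac\pi2$.

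Next let $|y_j|\le\kappa/4$, with mutual distances at least $2\eps'$, where $\eps'\le\frac12$. Let $y^w$ be the increasing rearrangement of $y$. By (b), $\sum_\nu\sup\|\Psi_\nu(\cdot+iy^w)\|\le(C/\eps')^nb_0$. The invariance of $\Psi$ under the $D_j$ gives
\begin{equation}
\Psi(\theta)=S^w(\theta)\Psi(\theta^w),
\end{equation}
where $S^w$ is an ordered product of the factors $S(\theta_j-\theta_i)$ with $i<j$ and $y_i>y_j$. Insert (3.3) into $\int\Psi^\alpha\prod g_j$, expand $\Psi(\theta^w)$ into the $\Psi_\nu$, and shift the contour by $iy$ in each term. Since $\|S(x-it)\|\le e^{Ct}$ for $0\le t\le\kappa$, (a) with $q=1$ shows that $y$ has weight
\begin{equation}
(C/\eps')^nb_0\exp\Big(C\sum_{i<j}(y_i-y_j)_+\Big).
\end{equation}

Finally let $|y_j|\le\kappa/8$ and $\eps=\kappa/16n$. Given $\sigma$, we can choose the coordinates $y^\sigma_j$ one after the other, with $\eps\le\sigma_j(y_j^\sigma-y_j)\le2\eps$ and with mutual distances at least $\eps/2n$. The sum in (3.4) then changes by at most $2n^2\eps=O(n)$. Now (b) gives (3.2). The series $\sum\Psi_\nu$ converges uniformly, also with respect to $\|X\|_*\le1$. This gives analyticity. It also gives normality, because each $A\mapsto\Psi^A_\nu(\theta)$ is a vector functional. \QED

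\head{3.2. Decay in the particle number.}

\head{3.3 Proposition:} Let $S$ be admissible. For every $s>0$ there is $C_s$ such that
\[
\|\Psi^X_n(\theta)\|\prod_je^{-sm\cosh\theta_j}\le C_s\,e^{-n^{5/4}}\|X\|_*\qquad(X\in\FF,\ \theta\in\RR^n).
\]

{\it Proof:} Let $\|X\|_*=1$. By (3.2) we may assume that $n$ is large. If some $|\theta_j|$ exceeds $\Lambda:=2\log n$, the product is at most $e^{-smn^2/2}$, and (3.2) suffices. So let all $|\theta_j|\le\Lambda$.

The relations $D_j\Psi_n=\Psi_n$ extend to the domain of Lemma 3.2. Since $S(0)=-1$, the function $\Psi_n$ vanishes when two adjacent arguments coincide. By these relations it then vanishes when any two arguments coincide. We may thus take the $\theta_j$ distinct.

Put $\eps=\kappa/16\sqrt n$. Let $Z_j=\eps(T_j+i\sigma_j)$, where all $T_j,\sigma_j$ are independent, $\sigma_j=\pm1$ with equal probability, and $T_j$ has the density $(2\cosh\frac{\pi t}2)^{-1}$. The law of $Z_j$ is the harmonic measure of the strip $|\im z|<\eps$ seen from $0$. A bounded analytic vector function $f$ on this strip, continuous up to the edges and vanishing at distinct real points $t_i$, satisfies
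\[
\log\|f(x)\|\le\EE\log\|f(x+Z_1)\|-\sum_iG(x-t_i),\qquad G(x)=-\log\Big|\tanh\frac{\pi x}{4\eps}\Big| ,
\]
for real $x$. This follows by subharmonicity after division by $\prod\tanh\frac{\pi(z-t_i)}{4\eps}$, which has modulus one on the edges. We apply it to the variables $\theta_1,\dots,\theta_n$ in turn, using in the $i$-th step the zeros at $\theta_{i+1},\dots,\theta_n$:
\[
\log\|\Psi_n(\theta)\|\le\EE\log\|\Psi_n(\theta+Z)\|-\sum_{i<j}G(\theta_i-\theta_j).
\]
We order the arguments $\theta+Z$ by their imaginary parts, as in (3.3). At the ordered point the last term in (3.2) vanishes. Each pair $i<j$ with $\sigma_i=1$, $\sigma_j=-1$ contributes a factor $S(\theta_j-\theta_i+\eps(T_j-T_i)-2i\eps)$, and this event has probability $\frac14$. Uniformly in real $x$ we have $S(x-it)=S(x)(1+tQ(x))+O(t^2)$, and hence
\[
\log\|S(x-it)\|\le t\,\tau(x)+Ct^2
\]
for small $t\ge0$. Since $\tau$ is Lipschitz and $n^2\eps^2=O(n)$, we obtain
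\begin{equation}
\log\|\Psi_n(\theta)\|\le Cn\log n-\sum_{i<j}\big(G-\tfrac\eps2\tau\big)(\theta_i-\theta_j).
\end{equation}

It remains to bound this energy from below. We have
\[
G(x)=2\sum_{q\ \rm odd}q^{-1}e^{-q\pi|x|/2\eps},\qquad\int G=\pi\eps .
\]
The terms with $q\le n$ add up to $\pi\eps(1-\delta)\mu(x)$, where $0<\delta\le1/n$ and $\mu$ is a probability density. As a finite mixture of two-sided exponential densities, $\mu$ satisfies $\int|x|\mu\le\eps$ and $\hat\mu(p)\ge(1+\eps^2p^2)^{-1}$. The Lipschitz property gives $\tau\le(1-\delta)\,\tau*\mu+C\eps$. Therefore
\[
G-\tfrac\eps2\tau\ge v-C\eps^2,\qquad v:=\tfrac\eps2(1-\delta)(2\pi\mu-\tau*\mu).
\]
Here $v(0)\le C\log n$, and $\hat v=\frac\eps2(1-\delta)\hat\mu\,(2\pi-\hat\tau)$ is non-negative by (2.3). For $|p|\le1/\Lambda$ we have $\hat v(p)\ge c\eps p^2$ and $|\sum_je^{ip\theta_j}|\ge n/2$. Thus
\[
\sum_{i<j}v(\theta_i-\theta_j)=\frac1{4\pi}\int\hat v(p)\Big|\sum_je^{ip\theta_j}\Big|^2dp-\frac n2v(0)\ge\frac{c\,\eps n^2}{\Lambda^3}-Cn\log n .
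\]
The right-hand side of (3.5) is therefore at most $Cn\log n-cn^{3/2}/\log^3n$. This is less than $-n^{5/4}$ for large $n$. \QED

Let $\FF_s=U(0,s)\FF U(0,s)^*$. For $s\ge0$ this is a subspace of $\FF$ containing $\NN(0,s)$. The function $e^{-ims\sinh\theta}$ is bounded in $-\pi\le\im\theta\le0$ and equals $e^{-sm\cosh\theta}$ at $\theta-\ip$. Hence
\begin{equation}
\Psi_n^{U(0,s)XU(0,s)^*}(\theta)=\Psi_n^X(\theta)\prod_je^{-sm\cosh\theta_j}.
\end{equation}

\head{3.4 Lemma:} Let $S$ be admissible. Then every $A(O)$ is a factor of type III with $\Omega$ cyclic. If the corners $a,b$ of $O$ have the same time coordinate, the algebras $A(O+(0,s))$, $s\ge0$, generate $\NN(a)$.

{\it Proof:} We first show that $A\mapsto\Delta^{1/4}U(0,s)A\Omega$ is nuclear on $\NN$ for $s>0$. Its $n$-particle component is $w^{\otimes n}\Phi$, with $w=e^{-\frac12sm\cosh\theta}$ and $\Phi=w^{\otimes n}\Psi_n^A$. Let $\|A\|=1$. Then $\Phi$ is bounded by $Ce^{-n^{5/4}}$ on $\RR^n$, and by $e^{Cn\log(n+1)}$ for $|\im\zeta_j|\le\kappa/8n$. The three lines theorem, applied to $z\mapsto\Phi(\theta+2zy)$, bounds it by the geometric mean of these numbers for $|\im\zeta_j|\le\eps:=\kappa/16n$.

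Divide $\RR^n$ into cubes of side $\eps$, and expand $\Phi$ into its Taylor series at the centre of each cube. By Cauchy's estimates, the resulting rank one maps have norms adding up to at most that geometric mean times
\[
(2d)^n\Big(\sum_{\nu\in\ZZ}\|w\|_{L^2(|\theta-\eps\nu|\le\eps/2)}\Big)^n\le(Cn)^{n/2}.
\]
The sum over $n$ is finite. By \cite{BDL}, this nuclearity implies that there is a type I factor between $\NN(0,s)$ and $\NN$. By Poincar\'e covariance, the same holds for $\NN(b)\subset\NN(a)$ whenever $b\in W_a$.

The rest follows the pattern of \cite[Prop.\ 2.9]{LR} and \cite{Mu}. Write the type I factor as $1\otimes B(\HH_2)$. Then $\NN(a)=\NN_1\otimes B(\HH_2)$ and $\NN(b)=1\otimes\NN_2$, so $A(O)=\NN_1\otimes\NN_2'$ is a factor of type III. For two overlapping double-cones based on one line of constant time, choose the type I factor between the wedge algebras at the two ends of the overlap. Then one sees that their algebras generate the algebra $\NN_1\otimes\NN_2'$ of the double-cone over the union of the bases. As the right corner $b$ tends to infinity, these algebras generate $\NN(a)$, because $\bigcap_b\NN(b)=\CC1$. For the last equality, note that $\bigvee_b\NN(b)'$ is invariant under time translations and has $\Omega$ as a cyclic vector, hence is irreducible \cite[Prop.\ 3.3]{LR}. Cyclicity of $\Omega$ for $A(O)$ now follows by the Reeh--Schlieder argument. \QED

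\section{The boundary state}

\head{4.1. Contraction of pairs.}

For a function $\eta$ on $(\RR-\ip)^2$ put
\[
\beta(\eta)=\int k(u)\,\eta(-u-\ip,u-\ip)\,du ,
\]
and let $\beta_r=\beta^{\otimes r}\Sigma_{2r}/(2^rr!)$, with $\beta_0=1$. All functions to which we apply these functionals are continuous and decay sufficiently fast. On $(\RR-\ip)^{2r}$ the operators $D_j$, $j\geq1$, involve $S$ at real arguments only.

\head{4.1 Lemma:} $\beta_r=(\beta_{r-1}\otimes\beta)(\rho_{2r-1}\otimes1)$.

{\it Proof:} We omit the shifts by $-\ip$ in the arguments of $\eta$. Eq.\ (2.5) says that $\beta D_1=\beta$. Put
\[
Y(u,v)=R(u+\ip)_1\,S(u+v+i\pi)\,R(v+\ip)_1 .
\]
Continuing (2.4) in $\theta$ and $\theta'$ simultaneously gives $Y(u,v)S(v-u)=S(v-u)Y(v,u)$. By crossing symmetry,
\[
Y^{\gamma\delta}_{\alpha\beta}(u,v)=k_{\alpha\mu}(v)\,k_{\nu\gamma}(u)\,S^{\mu\nu}_{\beta\delta}(-u-v),
\]
so that $(\beta\otimes\beta)D_2\eta=\int Y^{\gamma\delta}_{\alpha\beta}(u,v)\,\eta^{\alpha\beta\delta\gamma}(-v,-u,v,u)\,du\,dv$. Consequently
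\begin{align*}
(\beta\otimes\beta)D_2D_1\eta&=\int\big(Y(u,v)S(v-u)\big)^{\gamma\delta}_{\alpha\beta}\,\eta^{\alpha\beta\delta\gamma}(-u,-v,v,u)\,du\,dv,\\
(\beta\otimes\beta)D_2D_3\eta&=\int\big(S(v-u)Y(v,u)\big)^{\gamma\delta}_{\alpha\beta}\,\eta^{\alpha\beta\delta\gamma}(-u,-v,v,u)\,du\,dv .
\end{align*}
In the second line we have exchanged $u$ and $v$ and used $S^{\alpha\beta}_{\gamma\delta}=S^{\delta\gamma}_{\beta\alpha}$. The two lines agree. Hence $\beta\otimes\beta$ is invariant under $D_2D_1D_3D_2$, the exchange of the two pairs.

It follows that $\beta^{\otimes r}$ is invariant under the stabilizer of the pairing $\{1,2\},\dots,\{2r-1,2r\}$, a group of order $2^rr!$. So $\beta_r$ is a sum with one term for each pairing of $2r$ points. Sorting the pairings by the partner of the last point gives the claim. \QED

\head{4.2 Proposition:} Let $s\ge0$, $h_j\in U(0,s)({\cal E}\otimes V)$ and $X=\phi(h_1)\cdots\phi(h_q)$. Then
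\begin{equation}
\langle\Omega_+,\phi_+(h_1)\cdots\phi_+(h_q)\Omega_+\rangle=\sum_r\frac{\sqrt{(2r)!}}{2^rr!}\int\bigotimes_{j=1}^rk(u_j)\;\Psi^X_{2r}(-u_1,u_1,\dots,-u_r,u_r)\,du .
\end{equation}

{\it Proof:} Let $\TT_n$ consist of the $V^{\otimes n}$-valued continuous functions on $-\frac\pi2\le\im\zeta_j\le0$ which are analytic inside and bounded by $C\prod(1+|\zeta_j|)^{-2}$. Let $\TT$ be the algebraic direct sum of the $\TT_n$.

For a permutation $w$, the operator $D(w)$ rearranges the arguments $\zeta_i$ of $\xi$, and multiplies by an ordered product of factors $S(\zeta_i-\zeta_j)$. There is one factor for each pair $i<j$ whose order is reversed. This product is defined at every complex point where the differences which occur have imaginary parts in $[0,\pi]$. It does not depend on the reduced word for $w$, as one sees by continuation from the real points along $\zeta=\theta+zy$, $0\le\im z\le1$. All products used below are of this kind.

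Let $h$ be one of the $h_j$, and put $Z(h)=r(h^\sharp)^*\rho_n$ and $E(h)=r(h^\sharp)^*\rho_n'$. In $Z(h)\xi$, one argument of $\xi$ is given a real value $u$, is moved to the last place, and is integrated against $h(u-i\pi)$. This produces factors $S(u-\zeta_j)$, so $Z(h)$ preserves $\TT$.

In the $i$-th term of $E(h)\xi$, with the other arguments $\theta_j$ real, the $i$-th argument has the value $-u$. Moving it to the boundary produces the factors $S(\theta_j+u)$, $j<i$. Then follow $R(u)$, the factors $S(u-\theta_j)$ for all $j\ne i$, and integration against $h(u-i\pi)$. We may shift $u$ to $u+\ip$. Then crossing symmetry gives
\[
S^{\alpha\mu'}_{\mu\beta}(u+\ip-\theta_j)=S^{\mu\alpha}_{\beta\mu'}\big(\theta_j-(u-\ip)\big).
\]
The left-hand side moves the reflected particle, with index changing from $\mu$ to $\mu'$, to the right past $\theta_j$. The right-hand side moves a particle of rapidity $u-\ip$, with index changing from $\mu'$ to $\mu$, to the left past $\theta_j$. Let $w_I$ be the permutation which moves a set $I$ of places to the front, keeping the order within $I$ and within its complement. We have shown that
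\begin{equation}
E(h)\xi=\sum_{i=1}^n(\beta\otimes1)D(w_{\{i,n+1\}})(\xi\otimes h).
\end{equation}
In this form it is clear that $E(h)$ preserves $\TT$. So does the operator
\[
\Gamma\xi:=\sum_{|I|\ \rm even}(\beta_{|I|/2}\otimes1)D(w_I)\xi .
\]
We claim that
\begin{equation}
\Gamma Z(h)=Z(h)\Gamma,\qquad\Gamma r(h)=\big(r(h)+E(h)\big)\Gamma .
\end{equation}
Both sides of the first equation are sums over a set $I$ and a place $i\notin I$. On both sides $I$ is moved to the front and contracted with $\beta_{|I|/2}$, and $i$ is moved to the end and contracted with $h$. No pair of arguments is exchanged twice. So the two sides use two reduced words for the same permutation, and they agree.

For the second equation, consider $\Gamma(\xi\otimes h)$. The sets $I$ which do not contain $n+1$ give $r(h)\Gamma\xi$. By Lemma 4.1, the others give a sum over a set $J$ and a place $i\notin J$, $i\le n$. The places $J,i,n+1$ are moved to the front in this order, and are contracted with $\beta_{|J|/2}\otimes\beta$. By (4.2), $E(h)\Gamma\xi$ is the same sum, again with a different reduced word. This proves (4.3).

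Put $T(h)=r(h)+Z(h)$ and $\xi=T(h_1)\cdots T(h_q)1$, so that $X\Omega=[\xi]$. By (4.3), $\Gamma T(h)=(T(h)+E(h))\Gamma$, and $\Gamma1=1$. Hence (2.7) gives
\[
\phi_+(h_1)\cdots\phi_+(h_q)\Omega_+=[\Gamma\xi]_+ .
\]
The vacuum component of this vector is $\sum_r\beta_r(\xi_{2r})$. Since $(\Sigma_n\xi_n)(\cdot-\ip)=\sqrt{n!}\,\Psi_n^X$, this is (4.1). \QED

\head{4.2. Convergence and normality.}

For $X\in\FF_s$, $s>0$, we define
\begin{equation}
\omega(X):=\sum_{r\ge0}\frac{\sqrt{(2r)!}}{2^rr!}\int\bigotimes_{j=1}^rk(u_j)\;\Psi^X_{2r}(-u_1,u_1,\dots,-u_r,u_r)\,du .
\end{equation}
This is the precise meaning of (1.3).

\head{4.3 Proposition:} Let $S$ be admissible. The series (4.4) converges absolutely, uniformly for $\|X\|_*\le1$, and $\omega$ is normal on $\NN(0,s)$. For $s\ge1$,
\begin{equation}
|\omega(X)-\langle\Omega,X\Omega\rangle|\le Ce^{-2ms}\|X\|_*\qquad(X\in\FF_s).
\end{equation}

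{\it Proof:} The numerical coefficients are at most $1$. By (3.6) and Prop.\ 3.3 with $s/2$ in place of $s$, the $r$-th term is at most
\[
C_{s/2}\,e^{-(2r)^{5/4}}\Big(\sup_u\|k(u)\|\int e^{-sm\cosh u}du\Big)^r\|X\|_* .
\]
These numbers are summable. Each term is normal by Lemma 3.2 and dominated convergence, since the unit ball of $\NN$ is metrizable in the weak topology. So the sum is normal. The term $r=0$ is $\langle\Omega,X\Omega\rangle$. By (3.6), translation from $\FF_1$ to $\FF_s$ reduces the bound on every other term by a factor at most $e^{-2m(s-1)}$. \QED

{\it Proof of Thm.\ 2.4(i):} By time translation we may take $a=(0,s)$. The space ${\cal E}\otimes V$ is dense in $\hh_R$ for the norm $\|h\|+\|h^\sharp\|$. By (3.1) and Prop.\ 4.3, eq.\ (4.1) therefore holds for all $h_j\in\hh_R(a)$. Again by (3.1), the power series of a product of exponentials converges in the norm $\|\cdot\|_*$. Hence
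\[
\omega\big(e^{i\phi(h_1)}\cdots e^{i\phi(h_q)}\big)=\langle\Omega_+,e^{i\phi_+(h_1)}\cdots e^{i\phi_+(h_q)}\Omega_+\rangle\qquad(h_j=h_j^\sharp).
\]
So $\omega$ is positive on the $*$-algebra spanned by these products. By normality and Kaplansky's density theorem it is a normal state of $\NN(a)$. Since $\Omega_+$ is cyclic for $\NN_+(a)$, the last formula identifies the GNS representation of $\omega$ with a representation $\pi$ on $\HH_+$ which takes $e^{i\phi(h)}$ to $e^{i\phi_+(h)}$. It is normal, its image is $\NN_+(a)$, and it is faithful because $\NN(a)$ is a factor. \QED

The isomorphisms for $W_b\subset W_a$ agree on $\NN(b)$, and they intertwine the time translations. This justifies the single symbol $\pi$.

\section{Local algebras and scattering}

\head{5.1. The induced net.}

{\it Proof of Thm.\ 2.4(ii):} By (i),
\[
B_+(O)=\NN_+(b)'\cap\NN_+(a)=\pi\big(\NN(b)'\cap\NN(a)\big)=\pi(A(O)).
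\]
This is a factor of type III by Lemma 3.4.

For cyclicity, choose double-cones $O_0,O_1$ with $\bar O_0\subset O_1$ and $\bar O_1\subset O$, such that the corners of $O_0$ have equal times. Let ${\cal C}$ be generated by the time translates of $B_+(O_1)$. By positivity of the energy, the closure of $B_+(O)\Omega_+$ contains ${\cal C}\Omega_+$.

We use the time-like tube theorem \cite{Bo} on the full plane. It says that the von Neumann algebra generated by the translates $U(y)AU(y)^*$, for $y$ in a neighbourhood of a time-like segment, contains the translates by all points of the double-cone spanned by the segment. Let ${\cal S}$ be the set of $s$ such that $B_+(O_0+(t,s))\subset{\cal C}$ for all $t$. It contains a neighbourhood of $0$. Fix $\delta>0$ smaller than the distance of $O_0$ from the boundary. Suppose that $s\ge0$ is an interior point of ${\cal S}$, and apply the theorem to the segments $[t-\delta,t+\delta]\times\{s\}$. For each segment, all operators involved lie in one algebra $\NN(a')$ with $a'\in M_+$, so we may apply $\pi$. We get $(s-\delta,s+\delta)\subset{\cal S}$.

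Thus ${\cal S}\supset[0,\infty)$. By Lemma 3.4, ${\cal C}$ contains the algebra $\NN_+$ at the left corner of $O_0$, for which $\Omega_+$ is cyclic. So $\Omega_+$ is cyclic for $B_+(O)$. It is then cyclic for every $B(I)$, since $B(L)\supset B_+(O)$. It is separating for these algebras because each of them commutes with some $\NN_+(b)$. \QED

\head{5.2. Scattering states.}

Far from the boundary, a local operator creates the same particle as it does on the full plane:

\head{5.1 Lemma:} Let $A\in\NN(t,s)$ with $s\ge1$, and $h=P_1A\Omega$. Then $h\in\hh_R(t,s)$, $h^\sharp=P_1A^*\Omega$, and
\[
\|\pi(A)\Omega_+-\phi_+(h)\Omega_+\|^2\le\|A\Omega-h\|^2+Ce^{-2ms}\|A\|^2 .
\]

{\it Proof:} Take $t=0$. The statements about $h$ follow from the form of the modular data. The form $X=(A-\phi(h))^*(A-\phi(h))$ belongs to $\FF_s$, with $\|X\|_*\le C\|A\|^2$ and $\langle\Omega,X\Omega\rangle=\|A\Omega-h\|^2$. For $f=f^\sharp\in\hh_R(0,s)$, the function $\eps\mapsto A^*e^{i\eps\phi(f)}$ is differentiable at $0$ in the norm $\|\cdot\|_*$. Hence
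\[
\omega(A^*\phi(f))=\langle\pi(A)\Omega_+,\phi_+(f)\Omega_+\rangle .
\]
The same argument applies to $\phi(f)A$, and both formulae extend linearly to $f=h$ and $f=h^\sharp$, respectively. So the left-hand side of the claim is $\omega(X)$, and (4.5) applies. \QED

We recall the Haag--Ruelle operators on the full plane, in the form used in \cite{BBS,Le}. Let $J$ be a compact interval of rapidities, and $O_J$ a double-cone whose base at time $1$ contains the velocities $\tanh J$ in its interior. Start from a local operator $A$ and a test function $f$, whose Fourier transform is supported close to the part of the mass shell given by $J$. Multiply this Fourier transform by $e^{it(p_0-\sqrt{p_1^2+m^2})}$, cut off the resulting test function smoothly within $tO_J$, and smear $A$ with it. For large $|t|$ one obtains $A_t\in A(tO_J)$, with $\|A_t\|$ polynomially bounded and
\begin{equation}
A_t\Omega=\psi+O(|t|^{-\infty}),\qquad A_t^*\Omega=O(|t|^{-\infty}).
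\end{equation}
Here $\psi$ is $P_1A\Omega$ times the Fourier transform of $f$ on the mass shell. By Lemma 3.4, these vectors are total in $L^2(J,V)$.

For outgoing particles we take $t\to+\infty$ and $0<J_1<\dots<J_n$. For incoming particles we take $t\to-\infty$ and $0>J_1>\dots>J_n$. In both cases the $tO_{J_j}$ can be chosen within $M_+$, mutually space-like, and ordered from left to right. Their distance from the boundary grows linearly in $|t|$.

\head{5.2 Proposition:} In both cases,
\[
\lim\pi(A_{1,t})\cdots\pi(A_{n,t})\Omega_+=[\psi_1\otimes\dots\otimes\psi_n]_+ .
\]

{\it Proof:} Put $h_j=P_1A_{j,t}\Omega$, $B_j=\pi(A_{j,t})$ and $e_j=B_j\Omega_+-\phi_+(h_j)\Omega_+$. By (5.1) and Lemma 5.1, the vectors $e_j$, $h_j-\psi_j$ and $h_j^\sharp$ are $O(|t|^{-\infty})$. Let $Y_j=\phi_+(h_n)\cdots\phi_+(h_{j+1})$ and $Y_n=1$. The fields in $Y_j$ are localized in wedges to the right of $tO_{J_j}$, so they commute with $B_j$ and $B_j^*$. Therefore
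\[
\|B_jY_j\Omega_+-Y_j\phi_+(h_j)\Omega_+\|^2=\big\langle e_j,\;B_jY_j^*Y_j\Omega_+-Y_j^*Y_j\phi_+(h_j)\Omega_+\big\rangle=O(|t|^{-\infty}).
\]
Using this for $j=n,\dots,1$ gives
\[
B_1\cdots B_n\Omega_+=\phi_+(h_n)\cdots\phi_+(h_1)\Omega_++O(|t|^{-\infty}).
\]
By (2.7), the right-hand side has the asserted limit. \QED

{\it Proof of Thm.\ 2.4(iii):} The sets $C_{\rm out}=\{0<\theta_1<\dots<\theta_n\}$ and $C_{\rm in}=-C_{\rm out}$ are fundamental domains for the signed permutations. Hence $\xi\mapsto[\xi]_+$ is unitary from each of the spaces $L^2(C_{\rm out},V^{\otimes n})$ and $L^2(C_{\rm in},V^{\otimes n})$ onto the $n$-particle space of $\HH_+$. The product vectors of Prop.\ 5.2 are total in these spaces, which gives completeness. Finally $[\xi]_+=[D(w_0)\xi]_+$, and $w_0$ maps $C_{\rm in}$ onto $C_{\rm out}$. So the incoming state with wave function $\xi$ is the outgoing state with wave function $D(w_0)\xi$. \QED

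For one particle the outgoing wave function is $R(\theta)\xi(-\theta)$. For two particles it is
\[
R(\theta_1)_1S(\theta_1+\theta_2)R(\theta_2)_1S(\theta_2-\theta_1)\,\xi(-\theta_1,-\theta_2).
\]

\section{Examples}

\head{6.1. The sinh-Gordon model.}

For a coupling $0<g<2$ and $b=\sin\frac{\pi g}2$, the S-matrix and its time delay are
\[
S(\theta)=\frac{\sinh\theta-ib}{\sinh\theta+ib},\qquad Q(\theta)=\frac{2b\cosh\theta}{\sinh^2\theta+b^2}.
\]
We have $S(0)=-1$, $Q>0$ and $\int Q=2\pi$. So $S$ is admissible, with $\tau=Q$. In terms of the blocks $(x)=\sinh(\frac\theta2+\frac{i\pi x}4)/\sinh(\frac\theta2-\frac{i\pi x}4)$ one has $S=-1/((g)(2-g))$. Consider
\[
R=\frac{(2-\frac g2)(1+\frac g2)}{(1)(1-E)(1+E)},\qquad E\in[0,1)\cup i\RR .
\]
These are the amplitudes of \cite{G1,CT} for boundary potentials even in the field and without boundary bound states. The Neumann condition corresponds to $E=1-\frac g2$.

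They are unimodular on $\RR$, and bounded and analytic for $0\le\im\theta\le\frac\pi2$. Eq.\ (2.4) is trivial, and (2.5) is equivalent to $R(\theta)R(\theta+i\pi)=S(2\theta)$. The latter holds because the product of $(x)$ at $\theta$ and at $\theta+i\pi$ is $(2x)$ at $2\theta$, while $(x+4)=(x)=1/(-x)$ and $(2)=-1$. So Thm.\ 2.4 applies.

\head{6.2. The $O(N)$ $\sigma$-models.}

Let $N\ge3$, $V=\CC^N$, $\nu=1/(N-2)$ and $x=\theta/2\pi i$. The S-matrix of \cite{ZZ} satisfies (2.1) and (2.2), see \cite{LS,AL}. On the traceless symmetric, the antisymmetric and the invariant tensors it has the eigenvalues
\[
s_+=-\frac{f(x)}{f(-x)},\qquad s_-=-s_+\frac{x+\nu}{x-\nu},\qquad s_0=s_+\frac{(x+\nu)(x+\frac12)}{(x-\nu)(x-\frac12)},
\]
where
\[
f(x)=\frac{\Gamma(\nu+x)\Gamma(\frac12+x)}{\Gamma(\frac12+\nu+x)\Gamma(1+x)} .
\]
By Stirling's formula they are bounded and analytic in a strip around $\RR$, and all equal $-1$ at $\theta=0$. The rational factors have decreasing phase. Hence $Q\le\tau:=-is_+'/s_+$. The integral representation of $\Gamma'/\Gamma$ gives
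\[
2\pi-\hat\tau(p)=2\pi\,\frac{1-e^{-2\pi\nu|p|}}{1+e^{-\pi|p|}} ,
\]
which is the Bethe ansatz kernel of \cite{HN}. This formula also shows that $\tau$ is even, Lipschitz and $O(\theta^{-2})$. So $S$ is admissible.

Up to a sign, Ghoshal's amplitude \cite{G2} for the free boundary condition is
\[
R=\pm\frac{\gamma(x)}{\gamma(-x)}\cdot1,\qquad\gamma(x)=\frac{\Gamma(\frac12+\frac\nu2+x)\Gamma(\frac14+x)}{\Gamma(\frac34+\frac\nu2+x)\Gamma(1+x)} .
\]
It is unitary on $\RR$, and bounded and analytic for $0\le{\rm Re}\,x\le\frac14$. Eq.\ (2.4) holds because all $S(\theta)$ commute. Write $s_0=-f_0(x)/f_0(-x)$ with $f_0=(x+\nu)(x+\frac12)f$. By the duplication formula, $\gamma(x-\frac14)\gamma(x+\frac14)$ is a constant multiple of $1/(xf_0(2x))$. This gives $R(\ip-u)=s_0(2u)R(\ip+u)$, which is (2.5). So Thm.\ 2.4 applies for every $N\ge3$ and both signs.

\section{Conclusion}

For an admissible S-matrix, every reflection matrix in the sense of Def.\ 2.2 is realized by a local and asymptotically complete theory on the half-space. As in the conformal case \cite{LR}, the local algebras are relative commutants in a non-local net on the boundary, and away from the boundary they are those of the theory on the full plane. The boundary condition is encoded in the state (4.4), which approaches the vacuum exponentially with the distance.

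We have excluded poles of $R$ in the closed strip $0\le\im\theta\le\frac\pi2$. This leaves out boundary bound states, and also the pole at $\ip$ which occurs when the boundary couples to a single particle. The models are defined by their scattering data, and we have not identified them with the quantization of a Lagrangian.

\appendix
\section{Crossing symmetry of matrix elements}

We prove Lemma 3.1. Let $\|X\|_*=1$. Define $a_{k,l}:F_l\to F_k$ by $\langle\xi,a_{k,l}\eta\rangle=\langle[\xi],X[\eta]\rangle$, so that $\|a_{k,l}\|\le2^{k+l}\sqrt{k!\,l!}$. Define $f_{k,l}$ recursively by
\begin{equation}
a_{k,l}=\sum_{j=0}^{\min(k,l)}c_j\,\Sigma_k(1_j\otimes f_{k-j,l-j})\Sigma_l,\qquad c_j=\frac1{j!\,(k-j)!\,(l-j)!},
\end{equation}
with $f_{k,l}$ invariant under $D$ on both sides. The term $j=0$ is then $f_{k,l}$ itself. The numbers $b_{k,l}=\|f_{k,l}\|/(2^{k+l}k!\,l!)$ satisfy $b_{k,l}\le1+\sum_{j\ge1}4^{-j}b_{k-j,l-j}/j!$, hence $b_{k,l}\le2$. So $\|f_{k,l}\|\le2^{n+1}n!$ for $k+l=n$. We shall show that
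\begin{equation}
e_{p,q}(g):=\ell(g^\flat)^*f_{p+1,q}-f_{p,q+1}\ell(g)=0\qquad(g\in\hh_L).
\end{equation}

By (2.7), weak commutativity of $X$ with $\phi_L(g)$ reads
\begin{equation}
\ell(g^\flat)^*a_{k+1,l}-a_{k,l-1}\ell(g^\flat)^*\lambda_l=a_{k,l+1}\ell(g)-\lambda_k^*\ell(g)a_{k-1,l}.
\end{equation}
Insert (A.1) on the left, and use $\ell(g^\flat)^*\Sigma_{k+1}=\Sigma_k\ell(g^\flat)^*\lambda_{k+1}$. Consider the $j$-th term of $a_{k+1,l}$. The first $j$ summands of $\lambda_{k+1}$ act on the first $j$ places only and are absorbed by $\Sigma_l$. Together they cancel the $(j-1)$-st term of $a_{k,l-1}\ell(g^\flat)^*\lambda_l$. In the other $k+1-j$ summands, the factors after $D_1\cdots D_j$ are absorbed by $f_{k+1-j,l-j}$. The right-hand side of (A.3) is treated by the adjoint computation. Thus (A.3) becomes $\sum_jc_j\Sigma_kE_j\Sigma_l=0$, where, with $p=k-j$ and $q=l-j$,
\[
E_j=\ell(g^\flat)^*D_1\cdots D_j(1_j\otimes f_{p+1,q})-(1_j\otimes f_{p,q+1})D_j\cdots D_1\ell(g).
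\]

The operator $E_j$ does not change the first $j$ rapidities. Fix them, and fix row and column indices $\alpha=(\alpha_1,\dots,\alpha_j)$ and $\beta=(\beta_1,\dots,\beta_j)$ for the first $j$ places. The corresponding entry of $D_j\cdots D_1\ell(g)$ is $\ell(g^{\alpha\beta})$, where
\[
g^{\alpha\beta}_{\mu_j}(\theta)=g_{\mu_0}(\theta)\prod_{i=1}^jS^{\alpha_i\mu_i}_{\mu_{i-1}\beta_i}(\theta-\theta_i).
\]
This function lies in $\hh_L$. By (2.1), the complex conjugate of $S^{\alpha_i\mu_i}_{\mu_{i-1}\beta_i}(i\pi+\theta-\theta_i)$ is $S^{\beta_i\mu_i}_{\mu_{i-1}\alpha_i}(\theta-\theta_i)$. Hence $(g^{\alpha\beta})^\flat=(g^\flat)^{\beta\alpha}$, and the entry of $E_j$ is $e_{p,q}(g^{\alpha\beta})$. By induction on $k+l$, all $E_j$ with $j\ge1$ vanish. What remains is $E_0=e_{k,l}(g)=0$, which is (A.2).

Iterating (A.2), we get
\[
\ell(g_l^\flat)^*\cdots\ell(g_1^\flat)^*f_{n,0}=f_{n-l,l}(g_l\otimes\dots\otimes g_1),\qquad f_{n,0}=\sqrt{n!}\,\psi .
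\]
The operator $\ell(g^\flat)^*$ integrates the first variable against $g(\cdot+i\pi)$. Replacing $g_j$ by $g_j(\cdot-i\pi)$ times a basis vector of $V$ gives the inequality of the lemma. For $l=n$ the identity extends linearly to the algebraic tensor power of ${\cal E}\otimes V$. This is a core for the simultaneous shift of all arguments by $i\pi$, and $f_{0,n}$ is bounded. Hence $\psi$ is in the domain of $\Delta^{1/2}$. \QED

\end{document}
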